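\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\mug}{{\boldsymbol\mu}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Sdiv}{{S\text{-}\mathrm{div}}}
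\newcommand{\pdiv}{{p\text{-}\mathrm{div}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}

\title{Small points in division fields of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

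\begin{document}

\begin{abstract}
Let $\GG$ be the product of a torus and an abelian variety over a number field $\KK$, let $\Gamma$ be a finitely generated group of algebraic points of $\GG$, and let $S$ be a finite set of primes. We prove that the points of $\GG$ over $\KK^{\ab}(\Gamma^{\Sdiv})$ which lie outside the saturation of $\Gamma$ have the Bogomolov property. This settles the degree one form of R\'emond's conjecture for division at finitely many primes, with no hypothesis on the abelian variety, on $\Gamma$ or on $S$. The proof is a descent along inertia groups. That these groups are large enough is deduced from a study of Faltings heights in families.
\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be an abelian variety over a number field $\KK$, and let $\GG=\GG_m^t\times A$. The canonical height $\hat h$ of a point of $\GG(\Qbar)$ is the sum of the Weil heights of its first $t$ coordinates and of the N\'eron--Tate height of the last one, relative to a fixed ample symmetric line bundle. It vanishes exactly on torsion points. Extending the terminology of E.~Bombieri and U.~Zannier \cite{BZ}, one says that a subset of $\GG(\Qbar)$ has the \emph{Bogomolov property}, or property (B), if $\hat h$ has a positive lower bound on its non-torsion elements.

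The obvious way to violate this property is to divide a fixed point by larger and larger integers. As part of a generalization of Lehmer's problem, G.~R\'emond conjectured that the fields obtained in this way contain no other small points. For a subgroup $\Gamma\subseteq\GG(\Qbar)$ and a set of primes $S$, let $\Gamma^{\Sdiv}$ be the group of points $P$ such that $nP\in\Gamma$ for some $n\geq1$ with all its prime factors in $S$. We write $\Gamma^{\dv}$ when $S$ consists of all primes. The \emph{saturation} $\Gamma^{\sat}$ is the division group of the group generated by $\End(\GG_{\Qbar})\cdot\Gamma$. The following is the degree one form of \cite[Conjecture 3.4]{Rem}, extended to products by A.~Plessis \cite{Ple}; see also \cite{CD}.

\begin{conjecture}[R\'emond]\label{conj}
If $\Gamma\subseteq\GG(\Qbar)$ is finitely generated, then $\GG(\KK(\Gamma^{\dv}))\setminus\Gamma^{\sat}$ has property {\rm(B)}.
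\end{conjecture}

For $\GG_m$, the case of rank zero follows from the theorems of F.~Amoroso with R.~Dvornicich \cite{AD} and with U.~Zannier \cite{AZ} on abelian extensions. In positive rank, progress has been made on the subfields $\KK(\Gamma^{\Sdiv})$ with $S$ finite. Amoroso \cite{Amo} and Plessis \cite{Ple} dealt with one generator and one suitable prime. A.~Conti, I.~Del Corso, A.~Plessis and L.~Terracini \cite{CDPT} recently treated groups of any rank, provided that for all $p\in S$ but one the group $\Gamma$ consists of units at some place above $p$. Their paper is the starting point of this one.

Much less is known for abelian varieties, even in rank zero. M.~Baker and J.~Silverman \cite{BS} proved property (B) for $A(\KK^{\ab})$, which covers the torsion field when $A$ has complex multiplication. P.~Habegger \cite{Hab} treated the torsion field of an elliptic curve over $\Q$ by means of a supersingular prime. For the Weil height on $p$-adic Lie extensions there are criteria which require the local Galois image to be large in the global one \cite{CPT,Ter}. Finally, S.~Checcoli and G.~Dill \cite{CD} established a group-theoretic consequence of the conjecture, the freeness of the group of points modulo $\Gamma^{\sat}$.

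We prove the conjecture for division at finitely many primes, for every $\GG$. The maximal abelian extension of $\KK$ may be adjoined as well.

\begin{theorem}\label{thm:main}
Let $\GG=\GG_m^t\times A$, where $A$ is any abelian variety over a number field $\KK$. Let $\Gamma\subseteq\GG(\Qbar)$ be finitely generated, let $S$ be a finite set of primes, and put $\LL=\KK^{\ab}(\Gamma^{\Sdiv})$. There is $c>0$ such that
\[
\hat h(P-\gamma)\geq c\qquad\text{for all }P\in\GG(\LL)\setminus\Gamma^{\sat}\text{ and all }\gamma\in\Gamma^{\sat}.
\]
In particular, $\GG(\LL)\setminus\Gamma^{\sat}$ has property {\rm(B)}.
\end{theorem}

The constant depends on $S$, and we do not make it effective. Conjecture~\ref{conj} itself, which involves all primes at once, is not proved here, even for $\GG_m$.

Like \cite{CDPT}, we move a small point down a $p$-adic tower by using ramification at $p$. Such an argument stops at the largest subfield which is finitely ramified above $p$. For the multiplicative group, this subfield of $\KK(\Gamma^{\pdiv})$ is easily seen to be a number field. For $\KK(A[p^\infty])$ the same assertion is an instance of the unramified Fontaine--Mazur conjecture. It is predicted by the Mumford--Tate conjecture, and it is closely tied to the finiteness of isogenous abelian varieties of bounded Faltings height, which M.~Kisin and L.~Mocz \cite{KM} proved under that conjecture. The height bounds of \cite{JT} for fields of bounded root discriminant do not allow one to bypass it, since they concern only the Weil height. We therefore include an unconditional proof (Theorem~\ref{thm:inertia}).

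\subsection*{Consequences of the main theorem}
The first consequence is a statement about the Weil height. It applies in particular to the field $\KK(A[p^\infty])$, for every $A$ and every $p$.

\begin{cor}
Let $\Gamma\subseteq A(\Qbar)$ be finitely generated and let $S$ be finite. Then the field $\LL=\KK^{\ab}(\Gamma^{\Sdiv})$ has property {\rm(B)}. If $A'/\KK$ is an abelian variety such that every homomorphism $A_{\Qbar}\to A'_{\Qbar}$ maps $\Gamma$ to a finite group, then $A'(\LL)$ has property {\rm(B)} too.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\GG_m\times A'\times A$ and to the group $\{1\}\times\{0\}\times\Gamma$. The first two coordinates of any point of its saturation are torsion.
\end{proof}

In the presence of complex multiplication, torsion points of all orders can be included.

\begin{cor}\label{cor:cm}
Suppose that $A$ is zero or has complex multiplication. For $\Gamma$ finitely generated and $S$ finite, the set $\GG(\KK(\GG_{\tors},\Gamma^{\Sdiv}))\setminus\Gamma^{\sat}$ has property {\rm(B)}.
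\end{cor}

\begin{proof}
After a finite extension of $\KK$, all torsion points are defined over $\KK^{\ab}$.
\end{proof}

For $\GG=\GG_m$, Corollary~\ref{cor:cm} has no condition on units. It thus covers the example $\Gamma=\langle p,q\rangle$, $S=\{p,q\}$, which is left open in \cite{CDPT}.

\subsection*{Outline of the paper}
Sections~\ref{sec:heights} and~\ref{sec:isog} contain preliminaries on heights and on isogenies.

In Section~\ref{sec:inertia} we show that the inertia groups above $p$ span the Lie algebra of $\Gal(\KK(A[p^\infty])/\KK)$. If they did not, the graph construction of Tate, Zarhin and Faltings \cite{Fal} would give abelian varieties of bounded height with endomorphism rings of unbounded discriminant. Their fields of definition grow, so Northcott's theorem does not apply. Instead we take their Zariski closure in the moduli space and a $p$-adic limit of their endomorphisms. The limit defines families of isogenies which raise the height by a large amount on average, but not at the given points. This contradicts Zhang's inequality. For elliptic curves, the growth of the height under isogenies was studied in \cite{SU,Aut}.

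Section~\ref{sec:descent} contains the descent. Its use of Sen's theorem follows \cite{CPT,CDPT}. Each step shows only that a point is fixed by a larger group \emph{modulo torsion}, and for abelian varieties the resulting cocycles need not come from $\Gamma$. Habegger \cite{Hab} removed such cocycles with a central homothety. Homotheties are not central in our Galois groups, and we use instead a polynomial in a homothety, adapted to the grading that it defines.

Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

\subsection*{Notation}
\begin{itemize}
\item[--] All algebraic groups of the form $\GG$, including $\GG_m$, are written additively. Homomorphisms between them are taken over $\Qbar$, which we embed in $\C$.
\item[--] $T_p$ and $V_p$ are the integral and rational Tate modules.
\item[--] $\cO$ is the ring of integers of $\C_p$, and $\ord$ is the valuation with $\ord(p)=1$.
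\item[--] $B^\vee$ is the dual of an abelian variety $B$, and $h_F(B)$ is its stable Faltings height.
\item[--] $\omega_B$ is the module of invariant differentials of a semiabelian model of $B$.
\item[--] $\disc(B)$ is the absolute value of the discriminant of the lattice $\End(B)$ for the nondegenerate form $\operatorname{Tr}(xy\mid H_1(B(\C),\Z))$.
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminary results on heights}\label{sec:heights}

In this section $\HH$ is either $\GG_m$ or an abelian variety over $\KK$. We put $\|P\|=h(P)$ in the first case and $\|P\|=\hat h(P)^{1/2}$ in the second. This defines a Galois invariant norm on $\HH(\Qbar)\otimes\Q$.

\begin{theorem}[Amoroso--Zannier \cite{AZ}, Baker--Silverman \cite{BS}]\label{thm:ab}
There is $\eta>0$ such that every $P\in\HH(\KK^{\ab})$ with $\|P\|<\eta$ is torsion.
\end{theorem}

The next lemma is a special case of an observation of R\'emond; compare \cite[Section 1]{CDPT}.

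\begin{lemma}\label{lem:dirichlet}
Let $\Delta_0\subseteq\HH(\KK)$ be finitely generated. There is $\eta'>0$ such that, if $R\in\HH(\KK^{\ab})$ and $\|R-\delta\|<\eta'$ for some $\delta\in\Delta_0^{\dv}$, then $R\in\Delta_0^{\dv}$.
\end{lemma}

\begin{proof}
By Dirichlet's box principle there is $m_0$, independent of $\delta$, such that $\|m\delta-\delta_0\|<\eta/2$ for some $1\leq m\leq m_0$ and some $\delta_0\in\Delta_0$. If $\eta'=\eta/(2m_0)$, then $\|mR-\delta_0\|<\eta$, so $mR-\delta_0$ is torsion.
\end{proof}

Fix an embedding $\Qbar\subseteq\C_p$, inducing a place $v$ of $\KK$, and suppose that $\HH$ has split semistable reduction at $v$. Choose parameters for its formal group over the integers of $\KK_v$. For $0<r<1$, let $\HH(r)\subseteq\HH(\C_p)$ be the group of points of the formal group whose parameters have absolute value at most $r$.

\begin{lemma}\label{lem:congruence}
Let $E\subseteq\C_p$ be a complete discretely valued extension of $\KK_v$, and let $\tau$ be a $\KK_v$-automorphism of $E$ with $|\tau y/y-1|\leq r$ for all $y\in E^\times$. Then $\tau Q-Q\in\HH(r)$ for all $Q\in\HH(E)$.
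\end{lemma}

\begin{proof}
By Raynaud's uniformization \cite[Chapters II and III]{FC}, there are an extension $\widetilde\HH$ of an abelian scheme by a split torus $\mathbb T$ over the integers of $\KK_v$ and an equivariant surjection $\widetilde\HH(E)\to\HH(E)$ which identifies the formal groups. If $\HH=\GG_m$, take $\widetilde\HH=\mathbb T=\GG_m$. Since abelian schemes are proper and $\mathbb T$-torsors over $\cO_E$ are trivial, we have $\widetilde\HH(E)=\mathbb T(E)+\widetilde\HH(\cO_E)$. For points of $\mathbb T(E)$ the assertion is the hypothesis. For points of $\widetilde\HH(\cO_E)$ it holds because $\tau$ is the identity on $\cO_E$ modulo the ideal $\{|y|\leq r\}$.
\end{proof}

The proof of the following lemma uses the acceleration by powers of $p$ found in \cite{ADZ}.

\begin{lemma}\label{lem:liouville}
Given $r<1$ and $\theta>0$, there is $\varepsilon>0$ with the following property. If $Q\in\HH(\Qbar)$ satisfies $\|Q\|<\varepsilon$, and a proportion at least $\theta$ of its conjugates over $\KK$ lie in $\HH(r)$, then $Q$ is torsion.
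\end{lemma}

\begin{proof}
Embed $\HH$ in a projective space over $\KK$ so that the origin is $(1:0:\dots:0)$. Multiplication by $p$ maps $\HH(r)$ into $\HH(\max\{r^2,|p|r\})$. Hence, given $M>0$, there is $m$ such that $|x_i/x_0|\leq \exp(-M)$ on $p^m\HH(r)$ for all $i\geq1$. If $p^mQ\neq0$, one of the numbers $y=(x_i/x_0)(p^mQ)$ is nonzero, and
\[
h(y)=h(1/y)\geq\theta M/[\KK:\Q].
\]
On the other hand $h(y)\leq C(1+\|p^mQ\|^2)$, with $C$ depending only on the embedding. For $M$ large this forces $\|p^mQ\|\geq1$, and we take $\varepsilon=p^{-m}$.
\end{proof}

We also need a consequence of Zhang's inequality. An \emph{arithmetic variety} over a number field $F$ will be a normal integral scheme, projective and flat over $\cO_F$. A vertical Cartier divisor $\cE$, with the trivial metric at infinity, defines a height $h_\cE$. If $\cE$ lies above $p$, then $h_\cE(y)/\log p$ is the average of $\ord(y^*\cE)$ over the $p$-adic embeddings of the field of definition of $y$.

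\begin{lemma}\label{lem:zhang}
Let $\pi\colon\cY\to\cX$ be a generically finite surjective morphism of arithmetic varieties over $F$, whose generic fibres have dimension $d$. Let $\overline\cL$ be a positive rational multiple of the pull-back of $\cO(1)$, with its Fubini--Study metric, under a morphism $\cX\to\PP^N_\Z$ which is generically finite onto its image. Let $\cE$ be an effective Cartier divisor on $\cY$ lying above $p$. Assume that:
\begin{itemize}
\item[a)] $\pi^*\cL+\cE$ is nef on all fibres;
\item[b)] $\pi_*\cE\geq a\deg(\pi)\,\cX_v$, where $a\geq0$ and $\cX_v$ is the fibre at some place $v\mid p$.
\end{itemize}
If $h_{\overline\cL}\circ\pi+h_\cE\leq C$ on a Zariski dense set of algebraic points, then
\[
C\geq\frac{a\log p}{(d+1)[F:\Q]}.
\]
\end{lemma}

\begin{proof}
Put $\overline\cM=\pi^*\overline\cL+\cE$, and let $D>0$ be the degree of $\pi^*\cL$ on the $F$-scheme $\cY_F$. We have $\overline\cL^{d+1}\geq0$. By a), b) and the projection formula,
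\[
\overline\cM^{d+1}=(\pi^*\overline\cL)^{d+1}+\sum_{j=0}^d\cE\cdot\cM^j\cdot(\pi^*\cL)^{d-j}\geq\pi_*\cE\cdot\cL^d\geq aD\log p.
\]
Zhang's inequality \cite[Theorem 5.2]{Zha} says that the essential minimum of $h_{\overline\cM}$ is at least $\overline\cM^{d+1}/((d+1)[F:\Q]D)$. It is stated there for an ample generic fibre. The present case, where the generic fibre is nef and big, follows by adding a small multiple of an ample hermitian bundle, whose height is $O(1+h_{\overline\cM})$ on a dense open set.
\end{proof}

\section{Preliminaries on isogenies}\label{sec:isog}

Let $B$ be an abelian variety of dimension $g$ over $\Qbar_p$, and put $T=T_pB$. We recall the Hodge--Tate map
\[
\alpha_B\colon T\otimes\cO\longrightarrow\omega_{B^\vee}\otimes\cO.
\]
Let $\mathcal H$ be the $p$-divisible group of the Raynaud extension of $B^\vee$. The Weil pairing gives a surjection from $T$ onto the Tate module of the Cartier dual of $\mathcal H$. An element of the latter is a homomorphism $\mathcal H\to\mug_{p^\infty}$, and $\alpha_B$ is obtained by pulling back the invariant differential of $\mug_{p^\infty}$. This map is functorial in $B$. By a theorem of Fargues on $p$-divisible groups \cite{Far} (see also \cite[Section 1]{PS}, which includes $p=2$), \emph{the cokernel of $\alpha_B$ is killed by a power of $p$ which does not depend on $B$}.

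Let $\cF$ be the kernel of $\alpha_B$ and $\Omega=(T\otimes\cO)/\cF$ its image. Both are free of rank $g$, and $\cF\otimes\C_p$ is the part of weight one in the Hodge--Tate decomposition of $T\otimes\C_p$. For $e\in\End(T)$, let
\[
\beta(e)\colon\cF\longrightarrow\Omega
\]
be the map induced by $e$, and let $\ord\beta(e)\in[0,\infty]$ be the least valuation of an entry of its matrix. The Hodge--Tate decomposition depends only on the action of an open subgroup of inertia \cite{Tat}. So $\beta(e)=0$ whenever $e$ commutes with such a subgroup, for instance when $e\in\End(B)$.

For $k\geq0$, consider the isogeny of degree $p^{2gk}$
\[
f\colon B^2\longrightarrow B(e,k):=B^2/\{(x,ex):x\in B[p^k]\}.
\]
It depends only on $e$ modulo $p^k$. Put
\[
\varphi(B,e,k)=\ord\det\bigl(f^{\vee*}\colon\omega_{(B^2)^\vee}\to\omega_{B(e,k)^\vee}\bigr)-gk.
\]

\begin{lemma}\label{lem:graph}
There is an integer $c_0$, depending only on $g$ and $p$, such that:
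\begin{itemize}
\item[a)] $\varphi(B,e,k)+c_0\geq\max\{0,k-\ord\beta(e)\}$;
\item[b)] $|\varphi(B,e,k)|\leq c_0$ if $\beta(e)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Tate module of $B(e,k)$ is
\begin{equation}\label{eq:Tk}
T_k=\{(p^{-k}x,\ p^{-k}ex+y):x,y\in T\}\supseteq T^2.
\end{equation}
Let $\Omega_k\supseteq\Omega^2$ be the image of $T_k\otimes\cO$ in $\Omega^2\otimes\C_p$. By Fargues' theorem, $\ord\det f^{\vee*}$ differs by a bounded amount from the length of $\Omega_k/\Omega^2$, where $\cO/a\cO$ is given length $\ord a$. The first projection of $\Omega_k$ is $p^{-k}\Omega$, and its intersection with the second factor is $\Omega+p^{-k}\beta(e)\cF$. So that length is $gk$ plus the length of $(\Omega+p^{-k}\beta(e)\cF)/\Omega$. Both assertions follow.
\end{proof}

\section{The inertia condition}\label{sec:inertia}

This section is devoted to the following statement.

\begin{theorem}\label{thm:inertia}
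Let $A$ be an abelian variety over a number field $\KK$, and let $\fg_A\subseteq\End(V_pA)$ be the Lie algebra of the image of $\Gal(\Qbar/\KK)$. Then $\fg_A$ is spanned by the Lie algebras of the images of the inertia groups at the places of $\Qbar$ above $p$.
\end{theorem}

We use freely the theorems of Faltings \cite{Fal}: the $\fg_A$-module $V_pA$ is semisimple, and its commutant is $\End(A)\otimes\Q_p$.

\subsection{Hodge--Tate weights in a family}\label{ss:family}
Let $X$ be a smooth geometrically connected variety over a number field $F$, let $x_0\in X(F)$, and let $\cB\to X$ be a principally polarized abelian scheme. Put $H=H_1(\cB_{x_0}(\C),\Z)$ and $T=H\otimes\Z_p$. Let $\mathbf M\subseteq\GL(H_\Q)$ be the Zariski closure of the monodromy group of $X(\C)$, and assume that it is connected. By theorems of Deligne and Andr\'e \cite{Del1,And}, the group $\mathbf M$ is semisimple, and it is normalized by the Mumford--Tate group of every fibre. Write
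\[
\End(H_\Q)=\cC\oplus\cC',
\]
where $\cC$ is the space of $\mathbf M$-invariants and $\cC'$ is its unique $\mathbf M$-stable complement. After transport along a path, this is a decomposition of Hodge structures at every point of $X(\C)$. By the theorem of the fixed part, an element of $\cC$ which is a Hodge class at one point is a Hodge class at all points.

Let $\fs$ be a simple ideal of the $\Q$-Lie algebra $\Lie\mathbf M$, and let $E_\fs$ be the number field of endomorphisms of $\fs$ which commute with the adjoint action. Mumford--Tate groups being connected, $\fs$ is a Hodge substructure of $\End(H_\Q)$ on which $E_\fs$ acts by Hodge endomorphisms. It is not of type $(0,0)$. Otherwise its polarization would be definite, and the monodromy would act on $\fs$ through a finite group.

Hodge classes on abelian varieties over $\Qbar$ are absolute Hodge \cite{Del2}. Moreover, at every $p$-adic place, the $p$-adic comparison isomorphism matches their \'etale and de Rham components \cite[Theorem 0.3]{Bla}. We enlarge $F$ so that a Hodge projector onto each $\fs$, and the elements of each $E_\fs$, are defined over $F$ in both realizations.

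Let $\Pi\subseteq\GL(T)$ be the image of the \'etale fundamental group of the $F$-scheme $X$, with its Haar probability measure. For a place $v\mid p$ of $F$ and $x\in X(\overline{F_v})$, an \'etale path identifies $T_p\cB_x$ with $T$, uniquely up to $\Pi$. We write $\cF_x$ and $\beta_x$ for the objects of Section~\ref{sec:isog} attached to $\cB_x$.

\begin{lemma}\label{lem:family}
Let $e\in\End(T)$ be a nonzero element of $\cC'\otimes\Q_p$. There are a place $v\mid p$ of $F$, an integer $c_1$ and $\theta>0$ such that, for every $x\in X(\overline{F_v})$, the set
\[
\{\rho\in\Pi:\ord\beta_x(\rho e\rho^{-1})\leq c_1\}
\]
has measure at least $\theta$.
\end{lemma}

\begin{proof}
Let $L$ be the $\Q_p$-span of the $\Pi$-conjugates of $e$. Since $\Pi$ normalizes $\mathbf M_{\Q_p}$, we have $L\subseteq\cC'\otimes\Q_p$. Thus $L$ is a local system on $X$ on which $\mathbf M$ acts nontrivially. At a point $x$, its Hodge--Tate weights lie in $\{-1,0,1\}$, and the weight $-1$ occurs if and only if $\beta_x(L)\neq0$.

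We first show that, at $x_0$, some weight of $L$ at some place above $p$ is nonzero. The simple ideals of $\Lie\mathbf M\otimes\Q_p$ are the $\fs_{\mathfrak l}=\fs\otimes_{E}E_{\mathfrak l}$, where $E=E_\fs$ and $\mathfrak l\mid p$. One of them acts faithfully on $L$, and is then a subrepresentation of $\End(L)$ for $\Gal(\Qbar/F)$. The de Rham realization of $\fs$ is a filtered $E\otimes_\Q F$-module with $\operatorname{gr}^1\fs_{\mathrm{dR}}\neq0$. The comparison isomorphisms give
\[
\bigoplus_{v\mid p}\operatorname{gr}^1D_{\mathrm{dR},v}(\fs_{\mathfrak l})=(\operatorname{gr}^1\fs_{\mathrm{dR}})\otimes_EE_{\mathfrak l}\neq0.
\]
So $\fs_{\mathfrak l}$, and therefore $L$, has a nonzero weight at some place.

Next let $t_v$ be the sum of the weights of $L$ at $x_0$ and $v$. The determinant of the representation of $\Gal(\Qbar/\Q)$ induced from $L$ is Hodge--Tate of weight $t=\sum_v[F_v:\Q_p]t_v$. By class field theory it is the $t$-th power of the cyclotomic character, up to a character of finite order. The eigenvalues of Frobenius elements on $\End(T)$ have complex absolute value $1$, so $t=0$. Hence the weight $-1$ occurs at some place $v$, which we now fix. On a geometrically connected variety over $F_v$, a local system with one de Rham stalk has the same Hodge--Tate weights at all closed points \cite[Theorem 1.3]{LZ}. It follows that $\beta_x(L)\neq0$ for all $x\in X(\overline{F_v})$.

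It remains to make this uniform in $x$. Let $\mathbf G$ be the identity component of the Zariski closure of $\Pi$. It is reductive, because $\mathbf M_{\Q_p}$ is normal in it and the quotient is a quotient of the connected monodromy group of $\cB_{x_0}$. The Hodge--Tate decomposition at $x$ is given by a cocharacter of $\mathbf G_{\C_p}$ with weights $0$ and $1$ \cite{Sen2}. Such cocharacters form finitely many conjugacy classes, and the stabilizer of $\cF_x\otimes\C_p$ is parabolic. Hence the $\mathbf G$-orbits of the subspaces $\cF_x\otimes\C_p$ are finitely many closed subvarieties of a Grassmannian. Call their union $Y$. As $L$ is $\mathbf G$-stable, no subspace in $Y$ is preserved by $L$.

Choose $\rho_1,\dots,\rho_s\in\Pi$ such that the $\rho_je\rho_j^{-1}$ span $L$. The $\beta(\rho_je\rho_j^{-1})$ are sections of a vector bundle with no common zero on the projective variety $Y$. By the Nullstellensatz, the least of their valuations is bounded on $Y(\C_p)$, say by $c_1$. So for each $x$ the set in the statement contains some $\rho_j$, and with it every $\rho\in\Pi$ congruent to $\rho_j$ modulo $p^{c_1+1}$.
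\end{proof}

\subsection{Endomorphisms and the Faltings height}

\begin{proposition}\label{prop:disc}
If $(B_i)$ is a sequence of principally polarized abelian varieties of dimension $g$ over $\Qbar$ with $h_F(B_i)$ bounded, then $\disc(B_i)$ is bounded.
\end{proposition}

\begin{proof}
Suppose that $\disc(B_i)\to\infty$. Choose level $3$ structures, and pass to a subsequence which is generic in an irreducible subvariety of the moduli space: every proper closed subset contains only finitely many terms. Passing to a finite \'etale cover of the smooth locus, we obtain a family $\cB\to X$ as in \S\ref{ss:family}, with quasi-finite moduli map, and a generic sequence $x_i\in X(\Qbar)$ with $\cB_{x_i}=B_i$. Put $d=\dim X$ and fix a prime $p$.

\emph{Step 1: a limit of endomorphisms.}
Choose paths from $x_i$ to $x_0$ in $X(\C)$, so that $\End(B_i)\subseteq\End(H)$. If $\End(B_i)\subseteq\cC$, then $\End(B_i)$ is the ring of integral elements of $\cC$ which are Hodge classes everywhere, and this ring does not depend on $i$. So for $i$ large, $\End(B_i)\not\subseteq\cC$; in particular $d>0$. Projecting to $\cC'$ and rescaling, we find $e_i\in\End(B_i)\cap\cC'$ which is primitive in $\End(H)$. Along a subsequence, $e_i$ converges in $\End(T)$ to a nonzero element $e$ of $\cC'\otimes\Q_p$. Let $v,c_1,\theta$ be given by Lemma~\ref{lem:family}.

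\emph{Step 2: models.}
For a suitable $m$, sections of $(\det\omega)^{\otimes m}$ embed the minimal compactification of the coarse moduli space in some $\PP^N_\Z$. They generate $(\det\omega)^{\otimes m}$ for any semiabelian scheme over a normal base whose generic fibre is a principally polarized abelian variety. The resulting projective height $h$ satisfies $|h_F-h/m|=O(\log(2+h))$. For these facts see \cite[Chapter V, \S\S2 and 4]{FC}. Choose an arithmetic variety $\cX$ over $F$, containing $X$ as an open subset of its generic fibre, to which the map $X\to\PP^N_\Z$ extends. Let $\overline\cL$ be $2/m$ times the pull-back of $\cO(1)$. Then $h_{\overline\cL}(x_i)\leq C$ for some constant $C$.

Fix $k\geq c_1$. Let $X_k\to X$ be the connected Galois cover whose group is the image of $\Pi$ in $\GL(T/p^kT)$. Over $X_k$ we have an identification $\cB[p^k]=T/p^kT$, and hence an isogeny $f\colon\cB^2\to\cB(e,k)$. By Gabber's lemma \cite{Del3} there are an arithmetic variety $\cY$ and a generically finite surjection $\pi\colon\cY\to\cX$, factoring generically through $X_k$, such that $(\cB^2)^\vee$ and $\cB(e,k)^\vee$ extend to semiabelian schemes over $\cY$. The homomorphism $f^\vee$ extends too \cite[I.2.7]{FC}. Put
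\[
\cE=\operatorname{div}(\det f^{\vee*})-(gk-c_0)\operatorname{div}(p).
\]
This Cartier divisor lies above $p$, because $f$ divides multiplication by $p^k$. For a $\Qbar_p$-point $y$ in a suitable dense open subset of $\cY_F$, we have
\begin{equation}\label{eq:E}
\ord(y^*\cE)=\varphi(\cB_y,e,k)+c_0.
\end{equation}

\emph{Step 3: the hypotheses of Lemma~\ref{lem:zhang}.}
A general closed point of any vertical component is the specialization of such a $y$. So $\cE$ is effective, by \eqref{eq:E} and Lemma~\ref{lem:graph}~a). As $\Q$-line bundles, $\pi^*\cL\cong\det\omega_{(\cB^2)^\vee}$, and therefore $\pi^*\cL+\cE\cong\det\omega_{\cB(e,k)^\vee}$. A power of the latter is generated by global sections (\cite[IX.2.1]{MB}, \cite[V.2.1]{FC}). This gives hypothesis a).

Let $x\in X(\overline{F_v})$. The points of $X_k$ above $x$ correspond to the graphs of the conjugates $\rho e\rho^{-1}$, for $\rho\in\Pi$ modulo $p^k$. If $x$ lies in a suitable dense open set, each of them has the same number of preimages in $\cY$. Lemmas~\ref{lem:graph}~a) and~\ref{lem:family} then give
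\[
\sum_{\pi(y)=x}\ord(y^*\cE)\geq\theta(k-c_1)\deg\pi.
\]
Near the generic point of any component of $\cX_v$, the morphism $\pi$ is finite and flat, and $\pi_*\cE$ is the norm of $\cE$. If $x$ specializes to a general point of that component, the left-hand side is therefore $\ord(x^*\pi_*\cE)$, while $\ord(x^*\cX_v)\leq1$. This gives hypothesis b) with $a=\theta(k-c_1)$.

\emph{Step 4: the contradiction.}
For $i$ large we have $e_i\equiv e\pmod{p^k}$. The chosen path lifts $x_i$ to a point of $X_k$ at which the kernel of $f$ is the graph of the endomorphism $e_i$ on $B_i[p^k]$. Lift this point further to $y_i\in\cY(\Qbar)$. At every $p$-adic embedding $\beta(e_i)=0$, so \eqref{eq:E} and Lemma~\ref{lem:graph}~b) give $h_\cE(y_i)\leq2c_0\log p$. The $y_i$ are Zariski dense. By Lemma~\ref{lem:zhang},
\[
C+2c_0\log p\geq\frac{\theta(k-c_1)\log p}{(d+1)[F:\Q]}.
\]
None of the constants depends on $k$, so this is false for $k$ large.
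\end{proof}

\subsection{Proof of Theorem~\ref{thm:inertia}}
Let $\fh\subseteq\fg_A$ be the span of the Lie algebras of the inertia groups above $p$. It is stable under conjugation by the Galois group, so it is an ideal. Put $T=T_pA$ and $R=\End(A)\otimes\Z_p$. The ring $R$ is saturated in $\End(T)$; let $s$ be its rank. We claim that every $e\in\End(T)$ which commutes with $\fh$ lies in $R$.

Put $A_k=A(e,k)$. At every $p$-adic embedding, $e$ commutes with an open subgroup of inertia, so $\beta(e)=0$. By Faltings' isogeny formula \cite[Lemma 5]{Fal}, the difference $h_F(A_k^\vee)-2h_F(A^\vee)$ is $\log p$ times the average of $\varphi(A,e,k)$ over these embeddings. It is thus bounded, by Lemma~\ref{lem:graph}~b). The Faltings height is invariant under duality \cite{Ray}, and $B_k=(A_k\times A_k^\vee)^4$ has a principal polarization by Zarhin's trick. Proposition~\ref{prop:disc} shows that $\disc(B_k)$ is bounded. Since $\End(A_k)$ is an orthogonal direct summand of $\End(B_k)$, the integers $\disc(A_k)$ are bounded too. Equivalently, the lattices $R_k=\End(A_k)\otimes\Z_p$ in $M_2(R\otimes\Q_p)$ have volume bounded away from zero.

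Suppose that $e\notin R$. By \eqref{eq:Tk}, a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in M_2(R\otimes\Q_p)$ lies in $R_k$ if and only if
\[
a+be,\qquad d-eb,\qquad p^kb,\qquad p^{-k}(c+de-ea-ebe)
\]
all lie in $\End(T)$. The condition $b\in R$ defines a subgroup of $R_k$ of index at most $p^{ks}$. This subgroup is the kernel modulo $p^k$ of the linear map
\[
M_2(R)\longrightarrow\End(T),\qquad\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\longmapsto c+de-ea-ebe.
\]
The image of this map contains $R$ and $e$, so it has rank at least $s+1$. Hence the volume of $R_k$ is $O(p^{ks}p^{-k(s+1)})$, which tends to zero. This proves the claim.

As $\fg_A$ is reductive, $\fg_A=\fh\oplus\mathfrak u$ for an ideal $\mathfrak u$ commuting with $\fh$. By the claim $\mathfrak u\subseteq R\otimes\Q_p$, so $\mathfrak u$ is central. If $\mathfrak u\neq0$, there is a nonzero homomorphism of Lie algebras $\fg_A\to\Q_p$ vanishing on $\fh$. It integrates to a $\Z_p$-extension of a number field in which the inertia groups above $p$ are finite, hence trivial. A $\Z_p$-extension is unramified outside $p$, so this contradicts the finiteness of the class number. Therefore $\fh=\fg_A$. \qed

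\section{Descent along inertia}\label{sec:descent}

We return to the setting of Theorem~\ref{thm:main}. We may multiply $\GG$ by an elliptic curve and enlarge $\KK$. So we assume from now on that:
\begin{itemize}
\item[--] $A\neq0$, all endomorphisms of $A$ are defined over $\KK$, and $\Gamma\subseteq\GG(\KK)$;
\item[--] $A$ has split semistable reduction at the places above $S$;
\item[--] $G_q:=\Gal(\KK(\Gamma^{q\text{-}\mathrm{div}})/\KK)$ is a pro-$q$ group for each $q\in S$.
\end{itemize}
The group $\cG=\Gal(\LL/\KK)$ is a closed subgroup of $\Gal(\KK^{\ab}/\KK)\times\prod_{q\in S}G_q$. In particular it is pronilpotent. Let $\HH$ be $\GG_m$ or $A$. For $P\in\HH(\LL)$, write $[P]$ for its class in $\HH(\LL)\otimes\Q$, and put
\[
\diam(P)=\max_{\sigma\in\cG}\|\sigma P-P\|.
\]
A prime $p\in S$ is fixed throughout this section.

\subsection{A filtration generated by inertia}\label{ss:filtration}
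Let $\boldsymbol\gamma\in\GG^u(\KK)$ be a tuple of generators of $\Gamma$, and choose compatible division points $\boldsymbol\gamma/p^m$. The Galois action on these points embeds $G_p$ in $(T_p\GG)^u\rtimes\GL(T_p\GG)$. By the Weil pairing, the action on $T_p\GG_m$ is determined by the action on $T_pA$. So $\fg=\Lie G_p$ sits in an exact sequence
\[
0\longrightarrow\fn\longrightarrow\fg\longrightarrow\fg_A\longrightarrow0,\qquad\fn\subseteq(V_p\GG)^u.
\]

For a place $w\mid p$ of $\LL$, let $I_w\subseteq\cG$ be the wild inertia group. It maps trivially to $G_q$ for $q\neq p$, and its image in $G_p$ is the whole inertia group. By local class field theory, the images of the $I_w$ in $\Gal(\KK^{\ab}/\KK)$ generate a finitely generated $\Z_p$-module $C_p$. Thus all the $I_w$ lie in $\cG\cap(C_p\times G_p)$, which is a $p$-adic Lie group and is normal in $\cG$. Let
\[
\fw\subseteq\Lie C_p\oplus\fg
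\]
be the span of the $\Lie I_w$. It is a Lie subalgebra, stable under $\cG$.

\begin{lemma}\label{lem:grading}
The projection $\fw\to\fg$ is onto, and $\fw$ contains $\fn$. There is $Z\in\fw$ which acts as $1$ on $V_pA$ and as $2$ on $V_p\GG_m$. We have $\fw=\fw_0\oplus\fw_1\oplus\fw_2$, where $\operatorname{ad}Z=i$ on $\fw_i$, and $\fn=\fw_1\oplus\fw_2$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:inertia}, $\fw$ maps onto $\fg_A$. By Bogomolov's theorem \cite{Bog}, $\fg_A$ contains the identity. Let $Z$ be a preimage; it acts as $2$ on $V_p\GG_m$ by the Weil pairing. Then $\operatorname{ad}Z$ maps $\Lie C_p\oplus\fg$ into $\fn$, and it is diagonalizable on $\fn$ with eigenvalues in $\{1,2\}$. Since $\fw$ is stable under $G_p$, it contains $[Z,\fn]=\fn$. The lemma follows.
\end{proof}

Choose finitely many elements $X_j\in\Lie I_{w_j}$ which span $\fw$, and let $\Lambda$ be the $\Z_p$-lattice spanned by all their $\cG$-conjugates. We multiply the $X_j$ by a large power of $p$, so that the following hold: the exponential is defined on $\Lambda$ and commutes with the projections to $C_p$ and $\GL(T_pA)$; the element $\tau_j=\exp X_j$ lies in $I_{w_j}$; we have $[\Lambda,\Lambda]\subseteq p^2\Lambda$; and $\exp\Lambda$ acts trivially on $\HH[p^2]$ for both choices of $\HH$. For $n\geq0$ put
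\[
W_n=\exp(p^n\Lambda),\qquad N_n=\exp(p^n(\Lambda\cap\fn)).
\]
These are closed normal subgroups of $\cG$. The group $N_n$ is a free $\Z_p$-module, and it acts trivially on $\HH[p^\infty]$. The group $W_n$ is uniform, with Frattini quotient $W_n/W_{n+1}\cong\Lambda/p\Lambda$ \cite[Chapters 4 and 9]{DDMS}. Hence it is topologically generated by the exponentials of any spanning set of $p^n\Lambda$. The same applies to the Lie lattice $\bigoplus_i(\Lambda\cap\fw_i)$, which contains $p^a\Lambda$ for some $a\geq0$. We obtain two facts.
\begin{description}
\item[\rm(G1)] $W_n$ is topologically generated by the $\cG$-conjugates of the $\tau_j^{p^n}$.
\item[\rm(G2)] The closed group generated by the sets $\exp(p^n(\Lambda\cap\fw_i))$, for $i=0,1,2$, contains $W_{n+a}$.
\end{description}
Property (G1) plays the role of condition (NC) in \cite{CDPT}.

Finally, choose a rational integer $\lambda>1$ so close to $1$ in $\Z_p$ that $z=\exp((\log\lambda)Z)$ lies in $W_0$. Then $z$ acts on $\fw_i$ as $\lambda^i$. It acts on $\HH[p^\infty]$ as $\lambda^\kappa$, where $\kappa=1$ if $\HH=A$ and $\kappa=2$ if $\HH=\GG_m$.

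\subsection{One step of the descent}

\begin{lemma}\label{lem:step}
For each $k\geq1$ there is $\varepsilon_k>0$ such that, for all $n\geq0$, if $Q\in\HH(\LL)$ is fixed by $W_{n+k}$ and $\|Q\|<\varepsilon_k$, then $[Q]$ is fixed by $W_n$.
\end{lemma}

\begin{proof}
The hypotheses on $Q$ also hold for its conjugates. So by (G1) it suffices to show that $\tau Q-Q$ is torsion, where $\tau=\tau_j^{p^n}$ for a given $j$. Embed $\Qbar$ in $\C_p$ above $w_j$, and put $I=I_{w_j}$ and $I(n)=I\cap W_n$. For $n$ large, $I(n)=\exp(p^n(\Lambda\cap\Lie I))$, so these groups form a Lie filtration of $I$.

Let $E$ be the completion of the maximal unramified extension of the completion of $\KK$, and let $e$ be its absolute ramification index. As $\cG$ is pronilpotent, $\Gal(\LL E/E)$ is the direct product of $I$ and a group of order prime to $p$. Let $E_n/E$ be the totally ramified extension with group $I/I(n)$. Sen's theorem \cite{Sen1} gives a constant $c\geq0$ such that the upper ramification groups satisfy
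\[
I^{ne+c}\subseteq I(n)\subseteq I^{ne-c}
\]
for all large $n$. Fix $l$ with $le\geq2c+1$. Let $\varpi$ be a uniformizer of $E_{n+k}$, and let $\psi$ be the Herbrand function of $E_{n+k}/E$. For $n$ large, the normalized valuation of $\tau\varpi/\varpi-1$ in $E_{n+k}$ is at least
\[
\psi(ne-c)\geq\int_{(n-l)e+c}^{ne-c}[I:I^sI(n+k)]\,ds\geq[I:I(n-l)].
\]
Therefore
\[
\ord(\tau\varpi/\varpi-1)\geq\frac1{e\,[I(n-l):I(n+k)]}\geq e^{-1}p^{-(l+k)\dim\fw}.
\]
For the finitely many other $n$, the left-hand side is positive because $\tau$ is wild. So $|\tau\varpi/\varpi-1|\leq r$, with $r<1$ independent of $n$.

Every conjugate of $Q$ is defined over a field $E'=E_{n+k}(\varpi')\subseteq\LL E$, where $\varpi'^{\,m}=\varpi$ and $p\nmid m$. The quotient $\tau\varpi'/\varpi'$ is a principal unit whose $m$-th power is $\tau\varpi/\varpi$, so $|\tau\varpi'/\varpi'-1|\leq r$. Since $\cO_{E'}=\cO_E[\varpi']$, we get $|\tau y/y-1|\leq r$ for all nonzero $y\in E'$. By Lemma~\ref{lem:congruence},
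\[
\tau\sigma Q-\sigma Q\in\HH(r)\qquad\text{for all }\sigma\in\cG.
\]
The elements $\sigma$ which commute with $\tau$ modulo $W_{n+k}$ form a subgroup of $\cG$ of index at most $[W_n:W_{n+k}]=p^{k\dim\fw}$. For them, $\sigma(\tau Q-Q)\in\HH(r)$. As $\|\tau Q-Q\|\leq2\|Q\|$, we conclude by Lemma~\ref{lem:liouville} with $\theta=p^{-k\dim\fw}$.
\end{proof}

\subsection{Removing the torsion}
Lemma~\ref{lem:step} cannot be iterated as it stands, since its hypothesis is on $Q$ and its conclusion is on $[Q]$. The element $z$ lets us go back from classes to points, at a bounded cost in height.

\begin{proposition}\label{prop:descent}
There is $\varepsilon>0$ such that $[P]$ is fixed by $W_0$ for every $P\in\HH(\LL)$ with $\diam(P)<\varepsilon$.
\end{proposition}

\begin{proof}
We work in the quotient $M$ of $\HH(\LL)$ by its torsion of order prime to $p$. The torsion subgroup of $M$ is $D=\HH[p^\infty]$. Since $W_n$ is a pro-$p$ group, an element of $M$ fixed by $W_n$ lifts to a point fixed by $W_n$. So Lemma~\ref{lem:step} applies to elements of $M$.

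Let $R\in M$ be such that $[R]$ is fixed by $W_n$, and let $\sigma\in\exp(p^n(\Lambda\cap\fw_i))$. We claim that
\begin{equation}\label{eq:kill}
(\sigma-1)(\lambda^iz-\lambda^\kappa)R=0.
\end{equation}
Indeed $z^{-1}\sigma z=\sigma^{\lambda^{-i}}$, so that
\[
(\sigma-1)zR=z(\sigma^{\lambda^{-i}}-1)R=\lambda^\kappa(\sigma^{\lambda^{-i}}-1)R.
\]
This is \eqref{eq:kill} if $i=0$. If $i>0$, then $\sigma$ acts trivially on $D$. So $m\mapsto(\sigma^m-1)R$ is a continuous homomorphism $\Z_p\to D$, and \eqref{eq:kill} follows again.

Let $\cU$ be the $\Q$-span of the conjugates of $[P]$, and put $\cU_n=\cU/\cU^{W_n}$. The group $\cG$ acts on $\cU$ through a finite quotient. Hence $\cU\cong\cU^{W_n}\oplus\cU_n$, the space $\cU_n$ has no nonzero $W_n$-invariants, and $\cU_n=0$ for $n$ large. We must show that $\cU_0=0$. Below, $P'$ denotes an arbitrary conjugate of $P$.

\emph{Step 1: $z$ acts trivially on $\cU$.}
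Put $f(X)=\prod_{i=0}^2(\lambda^iX-\lambda^\kappa)\in\Z[X]$. Suppose that $z$ acts trivially on $\cU_n$ for some $n\geq1$. Then the class of $(z-1)P'$ is fixed by $W_n$. By \eqref{eq:kill} and (G2), the element
\[
Q=f(z)(z-1)P'
\]
of $M$ is fixed by $W_{n+a}$. Its norm is at most a fixed multiple of $\diam(P)$. If $\varepsilon$ is small enough, Lemma~\ref{lem:step} with $k=a+1$ shows that $[Q]$ is fixed by $W_{n-1}$. So $f(z)(z-1)=0$ on $\cU_{n-1}$. Now $z$ has finite order on this space, and no root of unity other than $1$ is a root of $f$. Hence $z$ acts trivially on $\cU_{n-1}$.

By descending induction, $z$ acts trivially on $\cU_0$. Since $z\in W_0$, it acts trivially on $\cU$. So do the commutators of $z$ with the elements of $N_0$. These form an open subgroup of $N_0$, because $1$ is not an eigenvalue of $z$ on $\fn$. Thus $N_b$ acts trivially on $\cU$, for some $b$ independent of $P$.

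\emph{Step 2: $W_0$ acts trivially on $\cU$.}
For $R\in M$ with $[R]\in\cU$, Step 1 allows us to define
\[
\chi_R\in\Hom(N_b,D),\qquad\chi_R(\nu)=\nu R-R.
\]
The map $R\mapsto\chi_R$ is additive and $\cG$-equivariant, and $\chi_R$ depends only on $[R]$. Any $\sigma\in W_0$ acts trivially modulo $p^2$ on $\Hom(N_b,T_p\HH)$. By the binomial formula, the operator $\sigma^{p^n}-1$ on $\Hom(N_b,D)$ is therefore the product of an automorphism and $p^n(\sigma-1)$.

Suppose that $\cU_n=0$ for some $n\geq1$. Let $\sigma\in W_0$ and $R=(\sigma-1)P'$. Since $\sigma^{p^n}\in W_n$ fixes $\chi_{P'}$, we get $p^n\chi_R=0$. So $R$ and $zR$ are fixed by $N_{n+b}$. By \eqref{eq:kill} with $i=0$ and by (G2), the element
\[
Q=(z-\lambda^\kappa)(\sigma-1)P'
\]
is fixed by $W_{n+a+b}$. Its norm is at most $(1+\lambda^\kappa)\diam(P)$. If $\varepsilon$ is small enough, Lemma~\ref{lem:step} with $k=a+b+1$ shows that $(z-\lambda^\kappa)(\sigma-1)=0$ on $\cU_{n-1}$. But $z-\lambda^\kappa$ acts there as the nonzero scalar $1-\lambda^\kappa$. So $W_0$ acts trivially on $\cU_{n-1}$, which forces $\cU_{n-1}=0$. A second descending induction gives $\cU_0=0$.

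The two conditions imposed on $\varepsilon$ depend neither on $n$ nor on $P$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We keep the assumptions of Section~\ref{sec:descent}. For $p\in S$, write $W^{(p)}$ for the group $W_0$ constructed there. Put
\[
U=\prod_{p\in S}W^{(p)}\subseteq\cG,\qquad\FF=\LL^U.
\]

\begin{lemma}\label{lem:base}
The field $\FF$ is an abelian extension of a number field.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:grading}, the image of $U$ in $\prod_{p\in S}G_p$ is open. Its preimage in $\cG$ is an open subgroup, generated by $U$ and by the kernel of $\cG\to\prod G_p$. This kernel embeds in $\Gal(\KK^{\ab}/\KK)$, so the quotient of the open subgroup by $U$ is abelian.
\end{proof}

Let $\Delta_0=\Hom(\GG^u,\HH)\cdot\boldsymbol\gamma$, a finitely generated subgroup of $\HH(\KK)$, and put $\Delta_\HH=\Delta_0^{\dv}$. There is no nonzero homomorphism between $\GG_m$ and $A$ in either direction, so
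\begin{equation}\label{eq:sat}
\Gamma^{\sat}=(\Delta_{\GG_m})^t\times\Delta_A.
\end{equation}
The last lemma is Kummer theory, in the form which goes back to Ribet \cite{Rib}.

\begin{lemma}\label{lem:kummer}
There is an integer $m\geq1$ such that $mP\in\HH(\FF)+\Delta_\HH$ for every $P\in\HH(\LL)$ whose class $[P]$ is fixed by $U$.
\end{lemma}

\begin{proof}
The cocycle $\sigma\mapsto\sigma P-P$ defines a class $\xi_P\in H^1(U,\HH(\LL)_{\tors})$, which vanishes if and only if $P\in\HH(\FF)+\HH(\LL)_{\tors}$. So it is enough to show that this cohomology group has finite exponent modulo the classes $\xi_\delta$ with $\delta\in\Delta_\HH\cap\HH(\LL)$. Its $p$-primary part is zero for $p\notin S$. For $p\in S$ it injects into $H^1(W_0,D)$, where $W_0=W^{(p)}$ is the Sylow $p$-subgroup of $U$ and $D=\HH[p^\infty]$. Consider the exact sequence
\[
0\longrightarrow H^1(W_0/N_0,D)\longrightarrow H^1(W_0,D)\longrightarrow\Hom(N_0,D)^{W_0}.
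\]
The group $W_0/N_0$ embeds in $C_p\times\GL(T_pA)$, so $z$ is central in it. By Sah's lemma, the first term is killed by $\lambda^\kappa-1$.

The last term is a cofinitely generated $\Z_p$-module. Its maximal divisible subgroup has finite index, and it is the image of $\Hom(\fn,V_p\HH)^{W_0}$. Recall that $W_0$ has open image in $G_p$. By Faltings' theorems, every element of $\Hom(\fn,V_p\HH)^{W_0}$ extends equivariantly to $(V_p\GG)^u$, and the extension lies in $\Hom(\GG^u,\HH)\otimes\Q_p$. Here the toric and abelian parts do not interact, as $z$ has different eigenvalues on them. Thus every element of the divisible subgroup is induced by $p^{-n}\phi$, for some $n\geq0$ and some $\phi\in\Hom(\GG^u,\HH)$. It is then the restriction of the $p$-primary class $\xi_\delta$, where $\delta=\phi(\boldsymbol\gamma/p^n)$. As $S$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
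By \eqref{eq:sat}, we can treat each coordinate separately. Let $P\in\HH(\LL)$ and $\gamma\in\Delta_\HH$ satisfy $\|P-\gamma\|<\varepsilon$. We show that $P\in\Delta_\HH$ if $\varepsilon$ is small enough.

A multiple of $\gamma$ is defined over $\KK$, so $\diam(P)<2\varepsilon$. Applying Proposition~\ref{prop:descent} to each $p\in S$, we see that $[P]$ is fixed by $U$. By Lemma~\ref{lem:kummer} we can write $mP=R+\delta$, with $R\in\HH(\FF)$ and $\delta\in\Delta_\HH$. Then
\[
\|R-(m\gamma-\delta)\|<m\varepsilon.
\]
By Lemma~\ref{lem:base}, $\FF$ lies in the maximal abelian extension of a finite extension of $\KK$. Lemma~\ref{lem:dirichlet}, applied over that number field, gives $R\in\Delta_\HH$ as soon as $m\varepsilon\leq\eta'$. Hence $mP\in\Delta_\HH$, and so $P\in\Delta_\HH$.
\end{proof}

\end{document}
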